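\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\CC}{\mathsf C}
\newcommand{\fl}{\mathsf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\title{Pressure Metric Rigidity for Convex Projective Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Toute isométrie de la métrique de pression sur la composante de Hitchin de dimension 3 d'une surface fermée de genre au moins 3 provient du groupe modulaire étendu et de la dualité.
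\vskip 0.2 truecm
\centerline{---------------------}
We prove that the isometry group of the pressure metric on the Hitchin component of dimension 3 of a closed surface of genus at least 3 is generated by the extended mapping class group and the contragredient involution. This was conjectured by Bridgeman, Canary and Labourie. The proof combines a curvature computation along the Fuchsian locus with length estimates that apply to every degenerating sequence of convex projective structures.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge3$. Both classical metrics on the Teichm\"uller space of $S$ have the extended mapping class group $\Mod(S)$ as their full group of isometries. This is a theorem of Royden \cite{Ro} for the Teichm\"uller metric, and of Masur and Wolf \cite{MW} for the Weil--Petersson metric. We prove a theorem of this kind in higher rank.

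\subsection*{Hitchin representations}
The {\em Hitchin component} $\HH=\HH_3(S)$ is the component of the space of conjugacy classes of representations of $\Gamma=\pi_1(S)$ in $\mathsf{SL}_3(\R)$ which contains Teichm\"uller space. It is a cell of dimension $16g-16$ and parametrizes the convex real projective structures on $S$. The copy of Teichm\"uller space is the {\em Fuchsian locus} $\FF$. It is the fixed set of the {\em contragredient involution} $\iota$, which replaces a representation by its inverse transpose.

Bridgeman, Canary, Labourie and Sambarino \cite{BCLS} used spectral radii to define an analytic Riemannian metric on $\HH$, the {\em pressure metric}. It restricts to a multiple of the Weil--Petersson metric on $\FF$, and is invariant under
$$\Lambda=\Mod(S)\times\ip{\iota}.$$

\subsection*{Isometries of the pressure metric}
Our main result is the following.

\begin{theorem}{\sc[Pressure Metric Rigidity]}\label{main}
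If $S$ has genus at least 3, then the isometry group of the pressure metric on $\HH_3(S)$ is $\Mod(S)\times\ip\iota$.
\end{theorem}

Bridgeman, Canary and Labourie \cite[Thm. 1.4]{BCL} proved that $\Lambda$ is the group of diffeomorphisms preserving the intersection function on $\HH\times\HH$, and conjectured Theorem \ref{main}. Wang \cite{Wa} recently extended the simple Hilbert length rigidity behind their result to all dimensions. These arguments read lengths of curves from the intersection of representations that are far apart. The pressure metric only records a second derivative along the diagonal, and it is not clear a priori that its isometries preserve the entropy or the Fuchsian locus.

Our proof uses the dimension in an essential way. We do not settle the corresponding question in dimension $d\ge4$, or in genus 2.

\subsection*{The Fuchsian locus and degenerations}
Theorem \ref{main} rests on a local result and a global one.

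\begin{theorem}{\sc[Rigidity along the Fuchsian locus]}\label{local}
An isometry of $\HH$ which preserves $\FF$ belongs to $\Lambda$.
\end{theorem}

Labourie and Wentworth \cite{LW} computed the pressure metric at points of $\FF$, and Dai \cite{Dai} computed its first derivatives. Neither computation distinguishes $\iota$ from the rotations $q\mapsto e^{i\theta}q$ of cubic differentials. We exclude these rotations by computing a component of the curvature.

Let $d$ be the pressure distance, and let $\delta(\rho)>0$ be the infimum of the lengths of paths which start at $\rho$ and leave every compact subset of $\HH$.

\begin{theorem}{\sc[Degeneration]}\label{global}
Suppose that $\{\rho_n\}$ leaves every compact subset of $\HH/\Mod(S)$. After passing to a subsequence, either $\delta(\rho_n)\to0$, or there are Dehn twists $T_n$ such that $d(\rho_n,T_n\rho_n)\to0$.
\end{theorem}

Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM} earlier estimated the pressure length of paths obtained by grafting Fuchsian representations. Here we need estimates which start from an arbitrary representation and remain valid as the entropy tends to zero.

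\subsection*{Structure of the proof}
In Section \ref{s:conn} we identify the connection on the normal bundle of $\FF$ and show that its parallel isometries are rotations. In Section \ref{s:curv} we compute a limit of the curvature at pinched surfaces and prove Theorem \ref{local}. Theorem \ref{global} is proved in Section \ref{s:paths}, by writing holonomies as products of positive matrices. In Section \ref{s:isom} we deduce that $\Lambda$ has finite index in the isometry group and apply Ivanov's commensurator theorem; this plan goes back to Farb and Weinberger \cite{FW} for Teichm\"uller space. A finite normal subgroup remains. We determine it using surfaces with many automorphisms, on which all invariant cubic differentials vanish.

\section{Convex projective structures and the pressure metric}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, where $C$ depends only on $S$ and on auxiliary choices made once and for all. We write $A\asymp B$ if $A\lesssim B\lesssim A$.

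\subsection{Convex projective structures}
Each $\rho\in\HH$ acts cocompactly on a strictly convex domain $\Omega\subset\mathbb{RP}^2$ with $C^1$ boundary \cite{CG}. We identify $\partial\Omega$ with $\partial\Gamma$. Finitely many traces embed $\HH$ in some $(0,\infty)^n$ as a closed, semi-algebraic, analytic submanifold.

Let $\ell_c(\rho)$ be the logarithm of the spectral radius of $\rho(c)$. The Hilbert length $\ell_c+\ell_{c^{-1}}$ lies between $\ell_c$ and $3\ell_c$. The Blaschke metric of $\Omega$ is non-positively curved and is bi-Lipschitz to the Hilbert metric with universal constants \cite{BH}. Thus Blaschke lengths are $\asymp\ell_c$. Labourie \cite{La} and Loftin \cite{Lo} identify $\HH$, equivariantly for the orientation preserving mapping class group $\Mod^+(S)$, with the bundle of holomorphic cubic differentials over Teichm\"uller space. The zero section is $\FF$.

\subsection{The pressure metric}
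We recall the construction of \cite{BCLS}. Fix a hyperbolic metric on $S$. The numbers $\ell_c(\rho)$ are the periods of a H\"older function $f_\rho$ on $T^1S$, which locally depends analytically on $\rho$. The {\em entropy} $h=h(\rho)$ is their exponential growth rate. It is analytic, and its maximum $1$ is attained on $\FF$ \cite{PS}.

Put $L=h\ell$, and let $m=m_\rho$ be the equilibrium state of $-hf_\rho$, scaled so that $m(L)=1$. Here we evaluate $m$ on a family of periods by integrating any H\"older function with those periods. The measure $m$ is ergodic and is a limit of weighted sums of closed geodesics. Along a path $\rho_t$ one has $m(L')=0$, and the pressure metric is
$$|\rho'|^2=m(L'').$$
With $y=\log h$, this reads
\begin{equation}\label{energy}
y'=-h\,m(\ell'),\qquad |\rho'|^2=y''-(y')^2+h\,m(\ell'').
\end{equation}

We also use the Patterson--Sullivan description of $m$, see Sambarino \cite{Sa}. Let $\xi(y)\in\R^3$ be a unit vector over $y\in\partial\Omega$, and let $\xi^*(x)$ be a unit covector defining the tangent line at $x$. There are measures $\nu^*,\nu$ on $\partial\Gamma$ such that the geodesic current of $m$ is
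\begin{equation}\label{product}
|\ip{\xi^*(x),\xi(y)}|^{-h}\,d\nu^*(x)\,d\nu(y).
\end{equation}
The functional $F\mapsto\int F(\xi)\,d\nu$ on even functions that are homogeneous of degree $-h$ is $\rho(\Gamma)$-invariant, and likewise for $\nu^*$.

\section{The connection along the Fuchsian locus}\label{s:conn}

\subsection{Cumulants}
Fix a point of $\FF$, with hyperbolic surface $X$, and use $X$ as the reference metric. At this point $f=1$, $h=1$, $dh=0$, and $m$ is the Liouville probability measure. Let $\fl_t$ be the geodesic flow. Let $\CC_n(F_1,\dots,F_n)$ be the integral over $(t_2,\dots,t_n)\in\R^{n-1}$ of the joint cumulant of $F_1,F_2\circ\fl_{t_2},\dots,F_n\circ\fl_{t_n}$. For $n\ge2$ this is the $n$th derivative of the pressure. It is unchanged by adding constants or coboundaries to the $F_j$.

In the next lemma, subscripts denote derivatives at $X$ in a smooth family of representations. Our convention is that $R(a,b,b,a)$ has the sign of the sectional curvature.

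\begin{lemma}\label{cumulants}
At $X$ we have $\ip{\partial_i,\partial_j}=\CC_2(f_i,f_j)$ and
\begin{align}
\ip{\nabla_i\partial_j,\partial_k}={}&\CC_2(f_{ij},f_k)-\tfrac12\CC_3(f_i,f_j,f_k),\label{christoffel}\\
R(\partial_i,\partial_j,\partial_j,\partial_i)={}&\CC_2(f_{ii},f_{jj})-\CC_2(f_{ij},f_{ij})+\CC_3(f_i,f_j,f_{ij})\notag\\
&-\tfrac12\CC_3(f_i,f_i,f_{jj})-\tfrac12\CC_3(f_j,f_j,f_{ii})\label{curvature}\\
&+|\nabla_i\partial_j|^2-\ip{\nabla_i\partial_i,\nabla_j\partial_j}+\ip{\partial_i,\partial_j}^2-|\partial_i|^2|\partial_j|^2.\notag
\end{align}
\end{lemma}

\begin{proof}
The identity $m(L_j)=0$ holds at every point, so $\ip{\partial_i,\partial_j}=m(L_{ij})=-m_i(L_j)=-m_j(L_i)$ everywhere. At $X$, differentiating the equilibrium state and its normalization gives
$$m_i(F)=-\CC_2(f_i,F),\quad m_{ij}(F)=-\CC_2(f_{ij},F)+\CC_3(f_i,f_j,F)+\ip{\partial_i,\partial_j}m(F).$$
The first two formulas follow. For the third, use
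\begin{align*}
R(\partial_i,\partial_j,\partial_j,\partial_i)={}&\partial_i\partial_j\ip{\partial_i,\partial_j}-\tfrac12\partial_i^2|\partial_j|^2-\tfrac12\partial_j^2|\partial_i|^2\\
&+|\nabla_i\partial_j|^2-\ip{\nabla_i\partial_i,\nabla_j\partial_j}.
\end{align*}
Substitute $\ip{\partial_i,\partial_j}=-\frac12(m_i(L_j)+m_j(L_i))$ and the corresponding expressions for the two norms. Third derivatives cancel, and the first line becomes $m_{ij}(L_{ij})-\frac12m_{ii}(L_{jj})-\frac12m_{jj}(L_{ii})$.
\end{proof}

\subsection{Holomorphic differentials}
The flat bundle of $X$ is $\R\oplus TX$. Over $T^1X$ it has a frame in which parallel transport along the flow is $\operatorname{diag}(e^t,1,e^{-t})$. A nearby flat connection differs by a matrix valued $1$-form $\theta$. Evaluating $\theta$ on unit vectors gives a matrix valued function $\Theta$ on $T^1X$, and transport solves $\dot z=(\operatorname{diag}(1,0,-1)+\Theta)z$. Solving for the expanding line $[1:w_2:w_3]$ to first order shows that we may take
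\begin{equation}\label{expansion}
f=1+\Theta_{11}+\sum_{j=2,3}\Theta_{1j}\int_0^\infty e^{-(j-1)t}\,\Theta_{j1}\circ\fl_{-t}\,dt+O(\Theta^3).
\end{equation}

Let $V_k\to\FF$ be the holomorphic bundle of holomorphic $k$-differentials, with its Petersson metric. We view $q\in V_k$ as a function on $T^1X$. By the Eichler--Shimura isomorphism,
$$T_X\HH=V_2\oplus V_3,$$
where $V_2=T_X\FF$ and $V_3$ is the $(-1)$-eigenspace of $\iota$. The vector $q$ is represented by the real part of a closed matrix valued $(1,0)$-form, whose entries in our frame are constant multiples of the function $q$. We normalize so that the derivative of $f$ in the direction $q$ is $\re q$; compare \cite{LW}.

A function on $T^1X=\Gamma\backslash\mathsf{PSL}_2(\R)$ has {\em weight} $n$ if rotation by $\alpha$ multiplies it by $e^{in\alpha}$. Let $\mathsf H_k$ consist of the bounded functions all of whose $\mathsf{PSL}_2(\R)$-translates are orthogonal to all functions of weight less than $k$. Fourier series in the fibres show that $\mathsf H_k\mathsf H_l\subset\mathsf H_{k+l}$. An element of $V_k$ is a lowest weight vector of a discrete series representation, so it lies in $\mathsf H_k$ together with its derivatives.

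Call a translate of an element of $V_2$ or $V_3$, or of one of its derivatives, a {\em holomorphic factor}. We obtain:
\begin{itemize}
\item[($*$)] A non-empty product of holomorphic factors has integral zero. So does a product of at least two holomorphic factors with a translate of a function whose weights lie in $[-3,3]$, or with a derivative of such a translate.
\end{itemize}
In particular, a product of three factors, each holomorphic or the conjugate of a holomorphic factor, has integral zero.

The diagonal matrix coefficient of a unit lowest weight vector is $\cosh^{-2k}(t/2)$. Hence there is $c_k>0$ such that
\begin{equation}\label{pairing}
\CC_2(F,\re q)=c_k\int F\re q\,dm
\end{equation}
whenever $q\in V_k$ and $F$ has weights in $[-k,k]$. This recovers the theorem of \cite{LW} that the pressure metric on $V_k$ is a multiple of the Petersson metric. Since $\iota$ is an isometry, $\FF$ is totally geodesic and $V_2,V_3$ are orthogonal and parallel along $\FF$.

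The following lemma is closely related to the main result of \cite{Dai}.

\begin{lemma}\label{chern}
Along $\FF$, the Levi-Civita connection induces the Chern connection on $V_2$ and on $V_3$.
\end{lemma}

\begin{proof}
Let $X_t$ have Beltrami coefficient $t\mu$, with $\mu$ harmonic. By Ahlfors' lemma, the derivative of the hyperbolic metric is the real part of a holomorphic quadratic differential $\varphi$. Let $q_t$ be a section of $V_k$, regarded as a family of tensors on $S$. The mixed second derivative of $\ell_c$ in the directions $\partial_t$ and $q_t$ is the $t$-derivative of the integral of $\re q_t$ over the $X_t$-geodesic in the class $c$.

This derivative is the period of $\re\dot q$, plus terms that come from the change of unit speed and from the displacement of the geodesic. The displacement solves a Jacobi equation, so it is obtained by convolving derivatives of $\re\varphi$ with $e^{-|s|}$ along the flow. The extra terms are therefore integrals of products of two factors, each holomorphic or conjugate to a holomorphic factor. By ($*$), they do not contribute to \eqref{christoffel}, and neither does the term $\CC_3$.

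By \eqref{pairing}, $\nabla_tq_t$ is thus the orthogonal projection of $\re\dot q$ to the real parts of elements of $V_k$. The tensor $\dot q$ has types $(k,0)$ and $(k-1,1)$ only, so $\nabla_tq_t$ is the projection of $\dot q$ to $V_k$. This connection is complex linear and metric. A holomorphic section of $V_k$ is a family of tensors depending holomorphically on $t\in\mathbb C$, so $\nabla^{0,1}=\bar\partial$.
\end{proof}

\subsection{Parallel maps}
The curvature of $V_k$ is strictly positive for $k\ge2$ \cite{Be,Sch}. That is, for $u\ne0$ the operator $R(u,iu)$ is $iP$ with $P$ Hermitian and definite, of a sign independent of $k$. A real linear map intertwining $iP$ and $iP'$ intertwines their squares, hence $P$ and $P'$, hence the complex structures. We conclude:

\begin{lemma}\label{linear}
Over a complex submanifold of $\FF$ of positive dimension, a parallel real linear map $V_k\to V_l$ is complex linear and holomorphic.
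\end{lemma}

\begin{proposition}\label{scalar}
A parallel orthogonal automorphism $A$ of $V_3\to\FF$ is multiplication by a complex constant.
\end{proposition}

The proof is suggested by the filtration by orders of vanishing on Teichm\"uller curves used by Yu and Zuo \cite{YZ}.

\begin{proof}
By Lemma \ref{linear}, $A$ is holomorphic and unitary. Let $\omega$ be an abelian differential of area one defining a square-tiled surface. Its Teichm\"uller disc consists of the forms $\omega_\tau=\omega+\tau\bar\omega$, $|\tau|<1$, of area $1-|\tau|^2$. Consider the meromorphic functions $\phi_\tau=A(\omega_\tau^3)/\omega_\tau^3$. Near a zero of order $n$, choose the coordinate $z$ with $\omega_\tau=d(z^{n+1})$ and write $\phi_\tau=\sum c_j(\tau)z^j$. The functions $c_j$ are holomorphic.

Let $D(\tau)\ge1$ be one plus the distance from $\tau$ to the orbit of $0$ under the Veech group, which is a lattice. Let $\hat\omega$ be $\omega_\tau$ rescaled to area one. In this paragraph constants depend on $\omega$. The hyperbolic systole and the shortest saddle connection of $\hat\omega$ are both at least $e^{-O(D)}$. The mean value inequality then bounds $\hat\omega$ in the hyperbolic metric by $e^{O(D)}$, so
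$$\|A\hat\omega^3\|=\|\hat\omega^3\|\le e^{O(D)}.$$
On a flat annulus of size $e^{-O(D)}$ about the zero, the Schwarz lemma bounds the hyperbolic metric by $e^{O(D)}|\hat\omega|$. The $L^2(|\hat\omega|^2)$ norm of $\phi_\tau$ on this annulus is therefore at most $e^{O(D)}$. Cauchy's estimate, in the coordinate of $\hat\omega$, gives
$$|c_{-j}(\tau)|\le e^{O(D(\tau))}(1-|\tau|^2)^{j/(2n+2)}\qquad(j>0).$$

Along almost every radius, $D(\tau)=o(|\log(1-|\tau|)|)$ by the logarithm law \cite{Su}. The same then holds in Stolz angles. So $c_{-j}$ has non-tangential limit zero almost everywhere, and it vanishes by the Luzin--Privalov theorem. Thus $\phi_\tau$ has no poles and is constant.

Square-tiled surfaces are dense up to scale, so $\omega^3$ is an eigenvector of $A$ for every non-zero abelian differential $\omega$. The eigenvalue is continuous and takes finitely many values, so it is constant. On a non-hyperelliptic surface the cubes span $V_3$, by Max Noether's theorem.
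\end{proof}

\section{Curvature near pinched surfaces}\label{s:curv}

For $u\in V_2$ and $q\in V_3$, the expression $R(u,q,q,u)$ is a real quadratic form in each variable. We first show that one of its components vanishes.

\begin{lemma}\label{type}
The component of $R(u,q,q,u)$ which is Hermitian in $q$ is also Hermitian in $u$.
\end{lemma}

\begin{proof}
Choose a chart at $X$, and flat connections $\theta$ whose first derivatives are the forms described above. The wedge product of two $(1,0)$-forms is zero. By flatness, the second derivative of $\theta$ on two directions of type $(1,0)$ is therefore closed. After a quadratic change of chart and a gauge transformation, it is zero. On mixed directions, the second derivative of $\Theta_{11}$ has weights in $[-3,3]$, as is true for any matrix valued $1$-form.

We must show that the coefficient of $u\,u\,q\,\bar q$ in \eqref{curvature} vanishes. By \eqref{expansion}, each cumulant term is built from at least two holomorphic factors and exactly one other factor. The latter is a translate either of $\bar q$ or of a mixed second derivative of $\Theta_{11}$. A cumulant is a combination of products of moments, indexed by partitions of these factors. Either the partition has one block, or it has a block consisting of holomorphic factors. In both cases the product vanishes by ($*$).

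Each remaining term contains the inner product, or the covariant derivative, of two coordinate vectors of type $(1,0)$. These vanish by ($*$) and \eqref{christoffel}.
\end{proof}

\begin{proposition}\label{aniso}
There are $X\in\FF$ and $q\in V_3$ for which $u\mapsto R(u,q,q,u)$ is not a Hermitian form on $V_2$.
\end{proposition}

The proof occupies the next three subsections.

\subsection{A family of deformations}
Present $S$ as the cyclic cover of degree $2g$ of a sphere with cone points of orders $2,2,2g,2g$, with monodromies $g,g,1,-1$. The deck group fixes a complex curve in $\FF$. An arc joining the two points of order 2 lifts to $g$ disjoint simple closed curves $\gamma_i$ with connected complement. Let $X_\eps$ be a point of the complex curve at which the $\gamma_i$ have length $\eps\to0$. Since the complement is connected, the Laplacians of the $X_\eps$ have a uniform spectral gap \cite{SWY}.

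We deform $X_\eps$ with three parameters $(\sigma,\tau,b)$. The first multiplies the lengths of the $\gamma_i$ by $e^\sigma$. In Fermi coordinates $(r,s)$ on their collars, we use the hyperbolic metric
$$\frac{\cosh^2r\,dr^2}{\sinh^2r+e^{2\sigma}}+(\sinh^2r+e^{2\sigma})\,ds^2.$$
In the coordinates $(\eps\sinh r,s/\eps)$ it is, near the ends of the collars, a smooth function of $\eps^2e^{2\sigma}\ge0$. The same is true of the holonomy of the complement, which is determined by the boundary trace $2\cosh(\eps e^\sigma/2)$. By the Ehresmann--Thurston principle we may extend the metric over the complement so that it depends smoothly on $\eps^2e^{2\sigma}$.

The parameter $\tau$ twists by distance $\tau$ along every $\gamma_i$. The parameter $b$ bulges along every $\gamma_i$, by the matrix with eigenvalues $e^{-b},e^{2b},e^{-b}$ in its centralizer. We realize both by $1$-forms supported in $|r|\le1$. The vectors $\partial_\sigma,\partial_\tau$ span a complex line in $V_2$, and $\partial_b\in V_3$.

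Let $\varpi=\cosh^{-2}r$ on the collars and $\varpi=\eps^2$ elsewhere. Call a family of functions on $T^1X_\eps$ {\em tame} if
\begin{itemize}
\item the functions and their first derivatives are $O(1)$ in $L^\infty$ and $O(\sqrt\eps)$ in $L^2$;
\item their lifts converge locally uniformly when a lift of any $\gamma_i$ is placed on the imaginary axis of the upper half-plane.
\end{itemize}
The limits are invariant under dilations. Call the family {\em localized} if it is also $O(\varpi)$. The entries of the first two derivatives of $\Theta$ in $(\sigma,\tau,b)$ are localized.

A family $q_\eps\in V_k$ with $\|q_\eps\|^2=O(\eps)$ is tame along a subsequence, by the mean value inequality and Cauchy's estimates. Its limit at $\gamma_i$ is a multiple of $(dz/z)^k$. The Poincar\'e series of $(dz/z)^k$ along $\gamma_i$ is localized, with limit $(dz/z)^k$ at $\gamma_i$ and $0$ at the other curves. Indeed, the collars of distinct lifts are disjoint, so the lifts whose collars do not contain a given point contribute $O(\eps^2)$ there.

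\subsection{Passing to the limit}
Let $Y$ be the space of oriented geodesics of the half-plane modulo dilations, with its Liouville measure. For a family $F$ as above, or for a derivative of $f$, let $F^\flat$ be the integral of the limit along geodesics. This is a function on $g$ copies of $Y$.

\begin{lemma}\label{limit}
There is $\varkappa$, a constant multiple of $\eps$, such that for $n=2,3$
$$\varkappa^{-1}\CC_n(F_1,\dots,F_n)\longrightarrow\int F_1^\flat\cdots F_n^\flat .$$
Here each $F_j$ is a first or second derivative of $f$ in $(\sigma,\tau,b)$, or the real part of a localized differential. The last one may also be the real part of any tame differential.
\end{lemma}

\begin{proof}
Let $\|F\|_u$ be the sum of the $L^2$ norms of $F$ and of its derivatives along the flow and the unstable horocycle flow. Define $\|F\|_s$ using the stable horocycle flow. For some $c>0$ and all $t\ge0$,
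$$|\Cov(F,F'\circ\fl_t)|\lesssim e^{-ct}\|F\|_u\|F'\|_s .$$
To see this, convolve $F$ and $F'$ with bumps of radius $\beta$ in $\mathsf{PSL}_2(\R)$. The error is $O(\beta+e^{-t})\|F\|_u\|F'\|_s$, because averaging one function in its uncontrolled direction can be moved to the other function, where it is contracted. Now apply the decay of matrix coefficients given by the spectral gap, and take $\beta$ to be a small power of $e^{-t}$.

Consider a joint cumulant of two to four time translates of tame functions, and split the times at their largest gap. The cumulant is a bounded combination of covariances between products on either side of the gap. These products have the relevant norms $O(\sqrt\eps)$. So the cumulant is $O(\eps e^{-c'T})$, where $T$ is the diameter of the set of times.

Fix the times, and suppose that one factor is localized. The mass of $\varpi$ at distance more than $r$ from the $\gamma_i$ is $O(\eps e^{-r}+\eps^2)$. Hence the full moment, divided by $\varkappa$, converges to the integral of the product of the limits. Products of two or more moments are $o(\eps)$, so the cumulant has the same limit.

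By \eqref{expansion}, second derivatives of $f$ also involve products of two translates, with exponentially decaying weights. A cumulant of products is a sum, over connected partitions of the factors, of products of cumulants. By the estimate above, terms with several blocks contribute $O(\eps^2)$ after integration over the times. For the term with one block, dominated convergence and Fubini's theorem give the result.
\end{proof}

Let $\mathcal T$ be the finite-dimensional space spanned by the functions $(\re c(dz/z)^k)^\flat$, for $c\in\mathbb C$ and $k=2,3$, on the individual copies of $Y$. Let $\Pi$ be the orthogonal projection to $\mathcal T$. For $i,j\in\{\sigma,\tau,b\}$ put
$$B_{ij}=f_{ij}^\flat-\tfrac12f_i^\flat f_j^\flat .$$
By \eqref{christoffel}, $\varkappa^{-1}\ip{\nabla_i\partial_j,e}\to\ip{B_{ij},e^\flat}$ for every tame family of tangent vectors $e$. It follows that $|\nabla_i\partial_j|^2=O(\eps)$, so $\nabla_i\partial_j$ is itself tame along subsequences. Testing against Poincar\'e series shows that $(\nabla_i\partial_j)^\flat=\Pi B_{ij}$. Now \eqref{curvature} gives
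\begin{equation}\label{gauss}
\varkappa^{-1}R(\partial_i,\partial_j,\partial_j,\partial_i)\longrightarrow\ip{B_{ii},B_{jj}}-\|B_{ij}\|^2-\ip{\Pi B_{ii},\Pi B_{jj}}+\|\Pi B_{ij}\|^2 .
\end{equation}

\subsection{The computation}
All collars contribute equally, so we work with one. For a geodesic from $\alpha$ to $\beta$, put $x=(\beta+\alpha)/(\beta-\alpha)$ and $s=\log|\beta/\alpha|$. Then $Y$ consists of two copies of the $x$-line, with Lebesgue measure. Geodesics crossing the axis have $x=\tanh(s/2)$ and $dx=ds/(\cosh s+1)$, and the copy records the direction of crossing. The others have $x=\coth(s/2)$ and $|dx|=ds/(\cosh s-1)$.

Let $P_1=x$ and $P_2=(3x^2-1)/2$ on $|x|<1$, extended by zero. Let $Q_1=(sx-2)/2$ and $Q_2=(s(3x^2-1)/2-3x)/2$ on $\R$. These are the Legendre functions. Since $Q_n$ is $\pi/2$ times the Hilbert transform of $P_n$, we have $\|Q_1\|^2=\pi^2/6$ and $\|Q_2\|^2=\pi^2/10$. Along a unit speed geodesic $\dot z=(z-\alpha)(\beta-z)/(\beta-\alpha)$, and integration gives
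$$\int(\dot z/z)^k\,dt=2Q_{k-1}\mp i\pi P_{k-1},$$
with opposite signs on the two copies. Thus $\mathcal T$ is spanned by $Q_1$ and $Q_2$, taken equal on the two copies, and by $P_1$ and $P_2$, taken opposite on the two copies.

By \eqref{expansion}, the integral of $f-1$ along a geodesic agrees to second order with the logarithm of the ratio of the perturbed and unperturbed $(1,1)$ entries of parallel transport. We compute this entry in $\R^{2,1}$. The Fermi coordinates of the deformed metric are $(r',e^\sigma s)$, with $\sinh r'=e^{-\sigma}\sinh r$. Far from the axis, a point is asymptotic to $\sinh r$ times the null vector $e^{-\sigma}(\cosh e^\sigma s,\sinh e^\sigma s,\pm1)$. Pair the vectors at the two ends, inserting the twist and the bulge if the geodesic crosses. We find that $f_i^\flat$ and $f_{ij}^\flat$ are the derivatives of $\log U$, where
$$U=\begin{cases}e^{-2\sigma}\big(e^{-b}\cosh(e^\sigma s+\tau)+e^{2b}\big)&\text{if }|x|<1,\\ e^{-2\sigma}\big(\cosh(e^\sigma s)-1\big)&\text{if }|x|>1.\end{cases}$$
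This is the formula on one copy. On the other, $\tau$ and $b$ change sign.

Hence $f_\tau^\flat=P_1$, $f_b^\flat=-P_2$ and $f_\sigma^\flat=2Q_1$, so $|\partial_\sigma|^2/|\partial_\tau|^2\to\pi^2$. On $|x|<1$,
\begin{gather*}
B_{\tau\tau}=\frac{1-2x^2}2,\qquad B_{\tau b}=\frac{9x^3-7x}4,\qquad B_{bb}=\frac{17+6x^2-27x^4}8,\\
B_{\sigma b}=sB_{\tau b}-P_2,\qquad B_{\sigma\sigma}=6Q_1+4+s^2B_{\tau\tau}.
\end{gather*}
All but the last vanish on $|x|>1$. By parity in $x$ and in the copy, each projection has one component. On one copy,
$$\ip{B_{\tau\tau},Q_1}=-\tfrac12,\quad\ip{B_{bb},Q_1}=-\tfrac52,\quad\ip{B_{\tau b},Q_2}=\tfrac12,\quad\ip{B_{\sigma b},P_2}=-\tfrac15 .$$
Also $\Pi B_{\sigma\sigma}=Q_1$. Indeed, $\int(\partial_\sigma\log U)^2\,ds/U$ is proportional to $e^\sigma$ at $\tau=b=0$, and its derivative is $2\ip{B_{\sigma\sigma},f_\sigma^\flat}$.

Put $N=B_{\tau\tau}B_{bb}-B_{\tau b}^2=(17-77x^2+87x^4-27x^6)/16$. On $[-1,1]$, using $\int s^2\,dx=2\pi^2/3$ and integration by parts,
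$$\int N=\frac{64}{105},\qquad\int s^2N=\frac{64\pi^2}{315}-\frac{38}{15},\qquad\int B_{bb}=\frac{17}5,\qquad\|B_{\sigma b}\|=\|sB_{\tau b}\| .$$
The contributions of one copy to \eqref{gauss}, for the pairs $(\tau,b)$ and $(\sigma,b)$, are therefore
\begin{align*}
R_\tau&=\frac{64}{105}-\frac{15}{2\pi^2}+\frac5{2\pi^2}=\frac{64}{105}-\frac5{\pi^2},\\
R_\sigma&=\Big(\int s^2N-15+\frac{68}5\Big)+\frac52+\frac1{10}=\frac{64\pi^2}{315}-\frac43 .
\end{align*}
A Hermitian form on a complex line is a multiple of the metric. If Proposition \ref{aniso} failed, we would thus have $R_\sigma=\pi^2R_\tau$, that is, $\pi^2=1155/128$. This is false, and the proposition is proved.

\begin{proof}[Proof of Theorem \ref{local}]
By \cite{MW}, after composing with a mapping class we may assume that the isometry fixes $\FF$ pointwise. Its derivative on $V_3$ is parallel. By Proposition \ref{scalar}, it is multiplication by a constant $\zeta$ of modulus one. If $\zeta^2\ne1$, invariance of the curvature forces $R(u,q,q,u)$ to be Hermitian in $q$. By Lemma \ref{type} it is then Hermitian in $u$, contrary to Proposition \ref{aniso}. So $\zeta=\pm1$. An isometry is determined by its derivative at one point, so ours is the identity or $\iota$.
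\end{proof}

\section{Short paths}\label{s:paths}

\subsection{Positive matrices}
Give the projectivized positive cone of $\R^3$ the Hilbert metric $\max_{i,j}\log(u_iv_j/u_jv_i)$. For a positive matrix $M$, let $\Delta(M)$ be the diameter of its set of columns. Let $\one=(1,1,1)$, and use the $\ell^1$ norm.

An arc $I\subset\partial\Omega$ lies in the triangle bounded by its chord and by the tangent lines at its ends. Take a basis along the three vertices, in the order: left end, intersection of the tangents, right end. Choose signs so that $I$ lies in the positive cone. By strict convexity, $x_2/x_1$ and $x_3/x_2$ increase along $I$.

If $I'$ is a closed arc in the interior of $I$, the basis of $I'$ is expressed in that of $I$ by a positive matrix $M$. The intersection of the tangents of $I'$ lies between its ends for both ratios. Hence the $2\times2$ minors of $M$ are positive, and
\begin{equation}\label{additive}
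\Delta(M)=\text{the variation of }\log(x_3/x_1)\text{ along }I'.
\end{equation}
In particular $\Delta$ is additive in $I'$.

A sequence of positive matrices $M_i$ defines a Markov chain $(J_i)$ on $\{1,2,3\}$, in which a path has weight $\prod M_i(J_{i-1},J_i)$. For a bi-infinite sequence with $\Delta(M_i)$ bounded, we take the limit of the finite chains. We use two elementary facts.
\begin{enumerate}
\item Put $\Delta_{ij}=\Delta(M_{i+1}\cdots M_j)$. Changing the value of $J_i$ changes the conditional law of $J_j$ by a factor between $e^{-\Delta_{ij}}$ and $e^{\Delta_{ij}}$, and conversely.
\item Suppose that the sequence is periodic and depends on $t$, and let $\ell$ be the logarithm of the spectral radius of a period. Then $\ell'$ is the mean per period of $\sum\partial_t\log M_i(J_{i-1},J_i)$. Moreover, $\ell''$ is the asymptotic variance per period of this sum, plus the mean per period of $\sum\partial_t^2\log M_i(J_{i-1},J_i)$.
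\end{enumerate}

\subsection{Twisting}
For an essential simple closed curve $\gamma$, put
$$\lambda=\ell_\gamma+\ell_{\gamma^{-1}},\qquad\eta=h\lambda,\qquad W=\inf_c\frac{h\ell_c}{i(c,\gamma)},$$
all evaluated at $\rho$. Thus $\eta$ and $W$ are the normalized length of $\gamma$ and the normalized cost of crossing it.

\begin{proposition}\label{twist}
There is $C$ such that, if $W\ge C(1+\eta)$, then
$$d(\rho,T_\gamma\rho)^2\lesssim(1+\eta)^5\log^2(2+\lambda)\,\frac\eta W .$$
\end{proposition}

\begin{proof}
\noindent{\em Step 1: coding by crossings.}
A co-oriented lift $e$ of $\gamma$ has a forward arc $I_e\subset\partial\Gamma$. Its {\em successors} are the lifts on its forward side which point away from $e$ and are not separated from $e$ by another lift. Choose equivariantly a tiling of $I_e$ by fundamental arcs for the stabilizer of $e$, whose endpoints are endpoints of successors. A {\em door} is a pair $o=(e,I)$, where $I$ is one of these tiles. The group $\Gamma$ acts freely on doors with two orbits, which we call {\em types}.

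Give each door, equivariantly, a basis of the triangle of $I_e$ in which the left end of $I$ is proportional to $\one$. The generator of the stabilizer which moves to the left is a diagonal matrix $D_o$ with decreasing entries. The variation in \eqref{additive} along $I$ is $\lambda$.

A {\em letter} $a$ is the $\Gamma$-orbit of a pair of doors $(o,o')$ such that $e'$ is a successor of $e$ with $I_{e'}\subset I$. Its change of basis matrix $M_a$ is positive, with columns within distance $\lambda$ of $\one$. A geodesic determines a door at each lift it crosses, namely the one whose tile contains its forward endpoint. A closed geodesic $c$ crossing $\gamma$ gives in this way a periodic word of $i(c,\gamma)$ letters, and $\rho(c)$ is conjugate to the product of their matrices. Every periodic word with matching types arises.

The twist deformation $\rho_t$ along $\gamma$ replaces $M_a$ by $M_a(t)=M_aD_{o'}^t$. It is a path in $\HH$ with $\rho_{t+1}=T_\gamma^{\pm1}\rho_t$. We take $t\in[0,1]$, and write $h_t,m_t$ for the entropy and measure of $\rho_t$. Since $|\ell_c'|\le\lambda\,i(c,\gamma)$, we have $h_t\asymp h$.

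Put $r(a)=\log\|M_a\one\|$. If $w=a_1\cdots a_n$ and $v$ is a unit vector within distance $\lambda$ of $\one$, then
\begin{equation}\label{almost}
\log\|M_w(t)v\|=r(w)+O(n\lambda),\qquad r(w)=\sum r(a_i).
\end{equation}
Apply this to closed words of one or two letters. After multiplying the bases of one type by a common scalar, we obtain $hr(a)\ge W-O(\eta)\ge W/2$ for every letter $a$.

The measure $m_t$ induces a shift-invariant measure $\mu_t$ on bi-infinite words, of total mass $p=i(m_t,\gamma)\lesssim1/W$. By \eqref{almost}, approximation by closed geodesics and \eqref{energy},
\begin{equation}\label{kac}
\sum_a\mu_t[a]\,hr(a)\lesssim1,\qquad|h_t'/h_t|\lesssim\eta/W .
\end{equation}
The tangent lines at backward points of a lift are positive on its forward triangle. Integrating \eqref{product} over these points gives
\begin{equation}\label{cylinder}
\mu_t[w]=\int F_t(M_w(t)v)\,d\nu_t(v).
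\end{equation}
Here $F_t$ is decreasing in each coordinate, homogeneous of degree $-h_t$, and depends only on $t$ and the type of the first door. The measure $\nu_t$ depends only on $t$ and the type of the last door. It is carried by unit vectors within distance $\lambda$ of $\one$.

Suppose that the first and last doors of $w$ have the same type. Comparing $M_w(t)v$ with $v$ in \eqref{cylinder} gives $\mu_t[w]\le pe^{-2n}$, if $C$ is large. Any word of $n$ letters contains such a subword with at least $(n-1)/2$ letters. So $\mu_t[w]\le pe^{1-n}$ for all $w$.

The number $\Delta_{0n}$ depends only on the first door and the last lift. The possible last lifts have disjoint forward arcs in the first tile, and each determines the first $n-1$ letters. Thus \eqref{additive}, applied to $\rho_t$, gives
\begin{equation}\label{decay}
\int\Delta_{0n}\,d\mu_t\lesssim\lambda pe^{-n}.
\end{equation}

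\smallskip\noindent{\em Step 2: reduction to a finite window.}
Let $Z_i$ be the logarithm of the $J_i$th entry of $D_{o_i}$. By fact (2),
$$m_t(\ell'')=\int\Psi\,d\mu_t,\qquad\Psi=\sum_{j\in\mathbb Z}\Cov(Z_0,Z_j).$$
This identity passes from closed geodesics to $m_t$, because $\Psi$ is bounded and continuous and $i(\cdot,\gamma)$ is continuous on currents.

Let $k=\lceil3\log(2+\lambda)\rceil$, and let $w$ be the word from $o_{-2k}$ to $o_{2k}$. Let $\psi_w(t)$ be the mean of $Z_0$ for the finite chain of $w$. Then $\psi_w'$ is the sum of the covariances of $Z_0$ and $Z_j$ for this chain. These are non-negative by the FKG inequality, since $2\times2$ minors are positive and each $Z_j$ is a decreasing function of $J_j$. Hence
\begin{equation}\label{monotone}
0\le\psi_w'\lesssim k\lambda^2,\qquad\int_0^1\psi_w'\,dt\le\lambda .
\end{equation}
By fact (1),
$$|\Psi-\psi_w'|\lesssim\lambda^2\sum_{j>k}(\Delta_{-j,0}+\Delta_{0j})+k\lambda^2(\Delta_{-2k,-k}+\Delta_{k,2k}).$$
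By \eqref{decay}, the $\mu_t$-integral of this error is $O(k\lambda^3e^{-k}p)=O(\lambda/W)$.

\smallskip\noindent{\em Step 3: integrating in $t$.}
We wish to apply \eqref{monotone} to $\int_0^1\sum_w\mu_t[w]\psi_w'\,dt$, but the weights depend on $t$. We remove this dependence by dividing the words into classes.

Each word of $4k$ letters has $hr(w)\ge2kW$. By \eqref{kac}, those with $hr(w)\ge A$ have mass $O(k/A)$. The words with $hr(w)\ge2kW(2+\lambda)$ therefore contribute $O(k\lambda/W)$, by the pointwise bound in \eqref{monotone}. Divide the others into $O(k)$ ranges $A\le hr(w)<2A$, and fix one range.

Cut $[0,1]$ into $O((1+\eta)A/W)$ intervals of length at most $W/((1+\eta)A)$. Fix one interval and a point $t_0$ in it. On this interval, the entries of $M_w(t)$ change by factors $e^{O(1/h)}$, and $h_t$ changes by $O(h/A)$. Also $|\log\|M_w(t)v\||\lesssim A/h$ by \eqref{almost}.

Partition the ball of radius $\lambda$ about $\one$ into $O((1+\eta)^2)$ cells of diameter at most $1/h$, and choose a unit vector $v_\alpha$ in each cell $\alpha$. Split \eqref{cylinder} according to the cell $\alpha$ containing $v$. Then classify the pairs $(w,\alpha)$ by $\alpha$, by the types of the two ends of $w$, and by the cell $\beta$ containing the direction of $M_w(t_0)v_\alpha$. There are $O((1+\eta)^4)$ classes. In one class, monotonicity and homogeneity of $F_t$ show that the mass of $(w,\alpha)$ is
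$$\asymp F_t(v_\beta)\,\nu_t(\alpha)\,\|M_w(t_0)v_\alpha\|^{-h_{t_0}} .$$
This is a function of $t$ times a function of $w$. The class has total mass $O(k/A)$. So the mass of $(w,\alpha)$ is $\lesssim(k/A)\pi(w)$ throughout the interval, for a probability vector $\pi$ independent of $t$. By \eqref{monotone}, the class contributes $O(k\lambda/A)$.

Summing over classes, intervals and ranges gives
$$\int_0^1m_t(\ell'')\,dt\lesssim(1+\eta)^5k^2\lambda/W .$$
Finally integrate \eqref{energy} over $[0,1]$. The term $y''$ has integral zero, since $h_t$ is periodic. The proposition follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Scaling}
Let $|c|_0$ denote length for a fixed hyperbolic metric on $S$.

\begin{proposition}\label{scale}
If $h=h(\rho)$ is small enough, $1\le D\le h^{-1/10}$, and
\begin{equation}\label{thick}
|c|_0/D\le h\ell_c(\rho)\le D|c|_0\quad\text{for all }c,
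\end{equation}
then $\delta(\rho)\lesssim h^{1/4}$.
\end{proposition}

The path will come from the following lemma.

\begin{lemma}\label{rays}
Let $a_1,\dots,a_N$ be positive, analytic, semi-algebraic functions on $\HH$, which include traces giving a closed embedding. Then every $\rho\in\HH$ is the initial point of a smooth path $(\rho_t)_{t\ge1}$ with
$$\log a_j(\rho_t)=v_jt+r_j(t),\qquad|r_j|+|tr_j'|+|t^2r_j''|\lesssim1,$$
for some constants $v_j$ depending on $\rho$.
\end{lemma}

\begin{proof}
Embed $\HH$ in $(0,1)^N$ as a closed subset, by the functions $b_j=a_j/(1+a_j)$. Its closure in $[0,1]^N$ is compact and semi-algebraic. By Hironaka's uniformization and resolution theorems \cite{BM}, this closure is the image of a compact analytic manifold on which the $b_j$ and $1-b_j$ are locally monomials times units. We discard components on which one of them vanishes identically; these map outside $\HH$.

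Cover the manifold by finitely many cubes $|y_i|<1/2$, in charts where this form holds on $|y_i|\le1$. Lift $\rho$ to a point $y$ of one cube, and put $y_i(t)=y_i|y_i|^{t-1}$. The $a_j$ remain finite and non-zero, so the image of this path lies in $\HH$. The monomials give $v_jt$. The units give $r_j$, and the bounds hold because $u^ne^{-u}$ is bounded for $u\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{scale}]
We use the Bowen--Series coding \cite{BS,Se}. It provides a partition of $\partial\Gamma$ into finitely many arcs $I_i$, a mixing finite graph of letters $a:i\to j$, and elements $g_a\in\Gamma$, such that $I_i$ is tiled by the arcs $g_aI_j$. The compositions $g_w$ contract exponentially, with bounded distortion, near the arcs $I_j$. Up to finitely many exceptions, primitive periodic words correspond bijectively to primitive conjugacy classes. Word length is comparable to $|c|_0$.

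Using a metric adapted to the contraction, enlarge $I_i$ slightly to a closed arc $U_i$ so that $g_aU_j$ lies in the interior of $U_i$. Choose its endpoints, and one interior point, to be fixed points of elements of $\Gamma$. Normalize the basis of the triangle of $U_i$ so that the interior point is proportional to $\one$ and the determinant is $\pm1$. Each letter now has a positive matrix $M_a(\rho)$, whose entries are analytic and semi-algebraic in $\rho$. For a periodic word, $M_w$ is conjugate to $\rho(g_w)$.

Let $B\ge1$ bound the absolute values of the logarithms of these entries. By \L ojasiewicz's inequality, the entries and their inverses are bounded by polynomials in finitely many traces. So \eqref{thick} allows us to take $B\lesssim D/h$.

Let $\mu$ be the equilibrium probability measure on the subshift corresponding to $m$. The Birkhoff sum of the length potential on a cylinder $[w]$ is $\log\|M_w\|+O(B)$. The Ruelle eigenmeasure of $[w]$ is therefore at most $e^{O(hB)}\|M_w\|^{-h}$, and the values of the eigenfunction have ratios $O(e^{O(hB)})$. Closing up $w$ with a bounded word and using \eqref{thick}, we obtain, for a constant $C$,
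$$\mu[w]\le\exp\big(CD-n/(CD)\big)\qquad(|w|=n).$$

A point lies in $O(n)$ of the arcs $g_wU_j$ with $|w|=n$ and given initial state. Indeed, these have sizes comparable to the disjoint arcs $g_wI_j$, and the sizes fall in $O(n)$ dyadic ranges. So \eqref{additive} gives $\sum_{|w|=n}\Delta(M_w)\lesssim nB$. Consequently
\begin{equation}\label{correlation}
\sum_{n\ge1}\int\min(1,\Delta_{0n})\,d\mu\lesssim D(D+\log B).
\end{equation}

Apply Lemma \ref{rays} to the entries of the $M_a$ and the traces. Compare a spectral radius with the largest weight of a closed path $(J_i)$. This gives $\ell_w(\rho_t)=t(\ell_w(\rho)+O(|w|))$. Since $hD$ is small, $h_t\asymp h/t$. Moreover \eqref{thick} holds at $\rho_t$ with $D$ replaced by $O(D)$. Thus \eqref{correlation} holds along the whole path, with $B\lesssim D/h_t$.

By Lemma \ref{rays}, $t\partial_t\log M_i=\log M_i+O(1)$ entrywise, and $t^2\partial_t^2\log M_i=O(1)$. The quantity $\log M_i(J_{i-1},J_i)$ is the logarithm of the transition probability of the chain, up to a telescoping term and constants whose sum over a period is $\ell_w$. With three states, the logarithm of a transition probability has bounded conditional second moment. Facts (1) and (2) therefore give
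$$|t\ell_w'-\ell_w|\lesssim|w|,\qquad|t^2\ell_w''|\lesssim\sum_{i=1}^{|w|}\Big(1+\sum_{n\ge1}\min(1,\Delta_{i,i+n})\Big).$$
By \eqref{thick}, $m_t(|\cdot|_0)\lesssim D$. Putting $\epsilon(t)=h_tm_t(t\ell'-\ell)$, we get
$$|\epsilon|+h_tm_t(t^2\ell'')\lesssim h_tD^2\big(D+\log(D/h_t)\big)\lesssim h_t^{1/2}.$$
In \eqref{energy} we have $y'=-(1+\epsilon)/t$, so
$$t^2|\rho'|^2=-t\epsilon'-\epsilon-\epsilon^2+h_tm_t(t^2\ell'').$$
Integrate against $dt/t$ over $[T,2T]$. This part of the path has length $O((h/T)^{1/4})$. Summing over $T=2^n$ bounds the total length by $O(h^{1/4})$. The path leaves every compact set, since $h_t\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{global}}
Write $h=h(\rho_n)$, and pass to subsequences freely. Call a sequence {\em moderate} if it is bounded by a constant times a power of $1+|\log h|$. Let $|c|\asymp h\ell_c$ be length in the Blaschke metric multiplied by $h$. This metric has entropy $\asymp1$. Let $\mathsf s$ be its systole.

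We first note that $\mathsf s\lesssim1$. By non-positive curvature and the Gauss--Bonnet theorem, embedded balls of radius $r$ have area $\asymp r^2$. A maximal $\mathsf s/20$-separated set thus spans a graph of bounded valence, in which a loop of length $T$ is represented by a path of $O(T/\mathsf s)$ edges. So the entropy is $O(1/\mathsf s)$.

Next let $\gamma$ be any essential simple closed curve, with $\eta$ and $W$ as before. Choose $c$ with $|c|\lesssim Wi(c,\gamma)$. Some segment of its axis, of length $O(W)$, crosses three consecutive lifts of $\gamma$. Two of the crossings have the same type. Closing up along $\gamma$ gives a loop $\beta$, based on $\gamma$ and crossing it essentially, with
\begin{equation}\label{dual}
\text{length of }\beta\lesssim W+\eta .
\end{equation}
The loops $\beta$ and $\gamma$ freely generate a free group. If $\eta\le1$, counting the products of the elements $\gamma^j\beta$, $0\le j\le1/\eta$, gives $\log(1/\eta)\lesssim W+1$.

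Suppose that $1/\mathsf s$ is not moderate, and let $\gamma$ be a systole, which is simple. Along a subsequence $\eta\log^2(2+\lambda)\to0$ and $W\to\infty$. Proposition \ref{twist} gives the second alternative. The same proposition applies if there are simple curves with $\eta$ moderate and $W$ not moderate. So we may assume that $1/\mathsf s$ is moderate, and that $W$ is moderate whenever $\eta$ is.

Start with a systole. Suppose that we have a connected union of closed geodesics, of moderate total length, which does not fill $S$. A boundary curve $\gamma$ of the subsurface it fills has moderate length. By \eqref{dual}, we may add a closed geodesic of moderate length crossing $\gamma$. The union stays connected and fills a larger subsurface. After boundedly many steps it fills $S$.

This union contains a graph with a single complementary disc. Collapse a maximal tree. We obtain a one-vertex cell decomposition of $S$, whose edges are represented by loops of moderate length. There are finitely many such decompositions up to homeomorphism. After applying mapping classes, we therefore have $|c|\le D|c|_0$ for all $c$, with $D$ moderate.

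Two geodesic segments of length less than $\mathsf s/4$ cross at most once, so $i(c,\alpha)\lesssim|c||\alpha|/\mathsf s^2$. For a fixed filling family $\{\alpha_j\}$ we have $|c|_0\lesssim\sum i(c,\alpha_j)$. Hence \eqref{thick} holds for a larger moderate $D$.

If $h$ were bounded below along a subsequence, all traces would be bounded along it, contrary to the hypothesis. So $h\to0$, and Proposition \ref{scale} gives $\delta(\rho_n)\to0$.\qed

\section{The isometry group}\label{s:isom}

Let $G$ be the isometry group of $\HH$. By the Myers--Steenrod theorem it is a Lie group acting properly. An isometry commuting with $\iota$ preserves $\FF$. So, by Theorem \ref{local},
\begin{equation}\label{centralizer}
\text{the centralizer of $\iota$ in $G$ is the discrete group $\Lambda$.}
\end{equation}

\subsection{Finite index}
\begin{proposition}\label{finite}
The group $\Lambda$ has finite index in $G$.
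\end{proposition}

\begin{proof}
By \eqref{centralizer}, $\iota$ acts as $-1$ on the Lie algebra of $G$. So the identity component $G^0$ is abelian, and $\iota$ inverts it. The group $\Lambda\cap G^0$ is abelian and normal in $\Lambda$, so it lies in $\ip\iota$. If $\iota\in G^0$, then $\iota$ both centralizes and inverts $G^0$, so $G^0$ is trivial, which is absurd. Thus $\Lambda\cap G^0=1$.

Fix $\rho\in\HH$, and suppose that $\rho_n=u_n\rho$, with $u_n\in G$, leaves every compact subset of $\HH/\Mod(S)$. Since $\delta(\rho_n)=\delta(\rho)>0$, Theorem \ref{global} gives Dehn twists $T_n$ with $d(\rho,u_n^{-1}T_nu_n\rho)\to0$. A subsequence of $u_n^{-1}T_nu_n$ converges to an element of the compact stabilizer of $\rho$. Some power of this element lies in $G^0$, which is open and normal in $G$. So a power of some $T_n$ lies in $G^0$, a contradiction.

Hence $\Lambda$ is cocompact in $G$. Since $\Lambda\cap G^0=1$, the group $G^0$ is a compact torus. Its elements of order 2 commute with $\iota$, so they lie in $\Lambda\cap G^0$. Therefore $G^0=1$, and the index is finite.
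\end{proof}

\subsection{Isometries commuting with mapping classes}
\begin{proposition}\label{odd}
An isometry $a$ of odd order which commutes with $\Mod^+(S)$ also commutes with $\iota$.
\end{proposition}

\begin{proof}
Let $Q$ be the product of the dihedral group $\ip{r,s\mid r^2,s^2,(rs)^{g-1}}$ and a group $\ip z$ of order 2. The monodromies $(s,s,r,z,rz)$ define a cover of the sphere with five cone points of order 2. The cover has genus $g$, so we may regard $Q$ as a subgroup of $\Mod^+(S)$.

Take a curve around the first two cone points, and a disjoint curve around the last two. The two discs lift to annuli. The region between the curves has monodromy group $\ip r$ and lifts to pairs of pants. Thus $Q$ preserves a pants decomposition of $S$.

A $Q$-invariant holomorphic cubic differential descends to the sphere with at most five simple poles, so it is zero. Hence the fixed set $E$ of $Q$ in $\HH$ lies in $\FF$. It is a totally geodesic complex submanifold of $\FF$, biholomorphic to the Teichm\"uller space of the five-punctured sphere. The isometry $a$ preserves $E$.

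We claim that $a$ fixes $E$ pointwise. Let $J$ be the complex structure of $E$. Then $a^*J$ is parallel, and it commutes with $J$ by the argument for Lemma \ref{linear}. So $J\circ a^*J$ is a parallel involution. The Weil--Petersson metric has negative sectional curvature \cite{Wo1}, so this involution is $\pm1$. Since $a$ has odd order, $a|_E$ is holomorphic. By the theorem of Royden and Earle--Kra \cite{EK}, it is a mapping class of the five-punctured sphere. It commutes with the finite index subgroup of liftable classes, and is therefore trivial.

Along $E$, the component $A:V_2\to V_3$ of the derivative of $a$ is parallel. It is holomorphic by Lemma \ref{linear}. We show that $A=0$ by comparing growth rates of norms.

Pinching the invariant pants decomposition gives a maximally noded stable curve with an action of $Q$. In the $Q$-fixed part of its local deformation space, choose a holomorphic disc, with coordinate $t$, whose only singular fibre is at $t=0$. The universal cover of the punctured disc maps to $E$. The monodromy commutes with $a$, so $A$ descends to the punctured disc. The bundles $V_k$ extend over $t=0$ as direct images of powers of the relative dualizing sheaf.

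We use Masur's computation \cite{Ma} of the norm of a section $q$ of $V_k$ with $q(0)\ne0$; here constants may depend on $q$. Near a node $zw=t'$, where $t'$ is a unit times a power of $t$, write $q=\phi\,(dz/z)^k$ with $\phi=\phi(0)+O(|z|+|w|)$. Put $T=|\log|t'||$. On a slightly smaller annulus, the hyperbolic metric is comparable to $|dz|/(T|z|\sin(\pi|\log|z||/T))$, see \cite{Wo2}. Integrating, we find
$$\|q(t)\|^2\asymp|\log|t||^{2k-1}\quad\text{or}\quad\|q(t)\|^2\asymp1,$$
according to whether or not $\phi(0)\neq0$ at some node. When $k=2$ only the first case occurs, since a non-zero quadratic differential on the sphere cannot have only three simple poles. Integrating away from the nodes also shows that a holomorphic section over the punctured disc extends over $0$ if its norm grows at most like a power of $|\log|t||$.

If $A\ne0$, then $A^*A$ has a parallel eigenbundle with non-zero eigenvalue. Project a suitable holomorphic section of $V_2$ to it. We get a holomorphic section $q\not\equiv0$ with $\|Aq\|$ a constant multiple of $\|q\|$. Both $q$ and $Aq$ extend over $0$. For some integers $j$ and $j'$, we then have $\|q\|^2\asymp|t|^{2j}|\log|t||^3$, whereas $\|Aq\|^2\asymp|t|^{2j'}$ or $\|Aq\|^2\asymp|t|^{2j'}|\log|t||^5$. This is impossible.

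So at a point of $E$ the derivative of $a$ preserves $V_2$, and hence $V_3$. It commutes with the derivative of $\iota$, and therefore $a$ commutes with $\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Ivanov \cite{Iv} proved that, for $g\ge3$, every isomorphism between finite index subgroups of $\Mod(S)$ is conjugation by a unique element of $\Mod(S)$. By Proposition \ref{finite}, conjugation thus defines a retraction $G\to\Mod(S)$. Its kernel $K$ is finite and contains $\iota$. We must show that $K=\ip\iota$.

By \eqref{centralizer}, the centralizer of $\iota$ in $K$ is $\ip\iota$. So $\ip\iota$ is a Sylow $2$-subgroup of $K$, and $K$ has a normal subgroup $K'$ of index 2 and odd order. Since $\iota$ fixes no non-trivial element of $K'$, the group $K'$ is abelian and $\iota$ inverts it. Suppose that a prime $p$ divides its order. The elements of order dividing $p$ form a subgroup $P$ which is normal in $G$.

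By Smith theory, the fixed set of $P$ in the cell $\HH$ is non-empty and connected. The representation of $P$ on the tangent space at a fixed point is faithful, and its isomorphism class does not depend on the point. Hence $\Mod^+(S)$ permutes the pairs $\{\chi,\bar\chi\}$ of non-trivial characters which occur in it. There are at most $8g-8$ such pairs.

Berrick, Gebhardt and Paris \cite{BGP} proved that a proper subgroup of $\Mod^+(S)$ has index at least $2^{g-1}(2^g-1)$, which exceeds $8g-8$. So $\Mod^+(S)$ fixes each pair, and then each character. It therefore centralizes $P$. By Proposition \ref{odd}, $P$ commutes with $\iota$. But $\iota$ inverts $P$ and $p$ is odd, a contradiction. Thus $K=\ip\iota$ and $G=\Lambda$.
\end{proof}

\end{document}
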